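\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\condC}{$(\mathbf C)$}

\title{Linearized Euler equations for hard spheres at fixed density and vanishing noise via Girsanov transformation.}
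\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract:} We derive the linearized Euler equations, with the true equation of state, for three-dimensional hard spheres at a fixed positive density. The spheres are coupled to a Langevin thermostat whose total effect over the hydrodynamic time is arbitrarily small, or tends slowly to zero. Earlier derivations for interacting fluids require either a vanishing density or a noise whose total effect diverges. The convergence holds in total variation for the law of the whole system, at every activity where the equilibrium state is strongly mixing. This includes all volume fractions up to $9\%$. The proof rests on a control of a Girsanov density which is uniform in the number of particles, and on the convexity of the spheres. The final passage to total variation is in the spirit of Jabir \cite{Jabir}. As a by-product we obtain a statement without noise: mass, momentum and energy are the only extensive conserved quantities of the infinite system with one square integrable derivative in the velocities.

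\section{Introduction}

We study the long-wavelength motion of hard spheres of diameter one in the torus $\T_L=(\R/L\mathbb Z)^3$, whose configuration $\omega_t=\{(q_i(t),v_i(t))\}_i$ evolves by
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
&dq_i=v_i\,dt,\qquad dv_i=-\nu v_i\,dt+\sqrt{2\nu}\,dW^i_t\qquad\text{between contacts},\\
&(v_i,v_j)\mapsto\big(v_i-((v_i-v_j)\cdot n)n,\ v_j+((v_i-v_j)\cdot n)n\big)\qquad\text{when }n=q_i-q_j\text{ has length }1.
\end{aligned}
\right.
\end{equation}
The $W^i$ are independent Brownian motions, and $\nu=0$ is Newtonian mechanics. Let $M$ be the standard Gaussian density on $\R^3$. The equilibrium state $\mu_L$ with activity $\lambda$ is the Poisson process of intensity $m(dq\,dv)=\lambda M(v)\,dq\,dv$, conditioned on the absence of overlaps. We write $\rho=\rho(\lambda)$ for its density in infinite volume, $\chi=\lambda\rho'(\lambda)$ for the variance of the number of spheres per unit volume, and $p=\int_0^\lambda\rho(s)\,ds/s$ for the pressure.

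A \emph{profile} is a function $\phi(x,v)=r(x)+u(x)\cdot v+\theta(x)(|v|^2-3)/2$, with $r,u,\theta$ real and smooth on $\T_1$. It defines a fluctuation field and a local equilibrium state:
\begin{equation}\label{eq:localeq}
\Yy(\phi)=L^{-3/2}\Big(\sum_i\phi(q_i/L,v_i)-\E_{\mu_L}\sum_i\phi(q_i/L,v_i)\Big),\qquad
\mu^\phi_L=\Gamma^\phi\mu_L,\qquad\Gamma^\phi=\frac{e^{\Yy(\phi)}}{\E_{\mu_L}e^{\Yy(\phi)}} .
\end{equation}
In this state the density, velocity and temperature are perturbed, to first order, by $L^{-3/2}(\chi r,u,\theta)$. If $L\nu\to\gamma$, fluid mechanics predicts that at time $tL$ the state is again a local equilibrium, with a profile $S_t\phi$ which solves
\begin{equation}\label{eq:euler}
\left\{
\begin{aligned}
&\chi\,\partial_tr+\rho\dv u=0,\\
&\rho\,\partial_tu+\nabla(\rho r+p\theta)=-\gamma\rho u,\\
&\tfrac32\rho\,\partial_t\theta+p\dv u=-3\gamma\rho\theta .
\end{aligned}
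\right.
\end{equation}
For $\gamma=0$ these are the linearized compressible Euler equations of the hard-sphere fluid.

To justify this prediction at a fixed density is the linear form of the hydrodynamic part of Hilbert's sixth problem (see Spohn \cite[Part I, Chapter 7]{Spohn}, and Pulvirenti and Simonella \cite{PS} for a recent discussion). The obstacle is to exclude extensive conserved quantities other than mass, momentum and energy (see also Doyon \cite{Doyon}). Ergodicity for a fixed number of spheres (Sinai \cite{Sinai}, Sim\'anyi \cite{Simanyi}) does not exclude them. The results of Gurevich and Suhov \cite{GS} concern quantities given by regular many-body potentials, a form that the dynamics is not known to produce.

Two ways around this obstacle have been followed. The first sends the density to zero and passes through the Boltzmann equation. Bodineau, Gallagher and Saint-Raymond \cite{BGS}, and the same authors with Simonella \cite{BGSS}, obtained linear fluid equations in this way, and Deng, Hani and Ma \cite{DHM} obtained nonlinear ones. For recent extensions of the kinetic step, see \cite{DJW,OAI}. The limit fluid is then an ideal gas. The second way, due to Olla, Varadhan and Yau \cite{OVY}, keeps the density fixed and adds random exchanges of momentum (see also Liverani and Olla \cite{LO}, and Olla and Xu \cite{OX} for the fluctuations of a chain). It yields the nonlinear Euler equations for smooth potentials and a modified kinetic energy. The intensity of the noise must however diverge in macroscopic time, and it is the noise that thermalizes the velocities.

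Our main result (Theorem \ref{thm:main}) proves \eqref{eq:euler} at fixed density for every $\gamma>0$, and for $\gamma=0$ when $L\nu$ tends to zero slowly enough. Such a noise cannot produce local equilibrium: without collisions, the limit for $\gamma=0$ would be free transport. Thermalization has to come from the collisions.

Our basic estimate resembles one in Jabir \cite{Jabir}, where a mean-field particle system is compared with its limit through their Girsanov density. A moment of this density is bounded on short time intervals, uniformly in the number $N$ of particles. The density is expanded into $N$ stochastic integrals, and exchangeability attributes a share of order $N^{-1/2}$ to each of them. We use a similar expansion in the opposite direction. Equilibrium estimates bound the density over the whole time interval, and sharing the cost among the spheres and the unit time intervals bounds the Girsanov drift of one sphere. This drift is a velocity gradient. When $\nu$ is of order $1/L$, the bound does not make its rescaled limit vanish, but it makes it square integrable. Now the velocity gradient of a conserved quantity solves the linearized equations of motion. Since spheres are convex, the squared length of a solution is convex in time, and a stationary solution with finite second moment must be constant between collisions. This forces the conserved quantity to be a classical one. A last Girsanov transformation gives the convergence in total variation.

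Several ingredients have a history. For finite-dimensional flows, Berestycki, Hamel and Nadirashvili \cite{BHN} and Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ} showed that only $H^1$ first integrals and eigenfunctions survive a weak diffusion. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} related such regularity to Lyapunov exponents. The convexity is the monotonicity property of semi-dispersing billiards \cite{Sinai,LW}. The infinite dynamics goes back to Sinai's cluster method and to Alexander \cite{Alexander}. Identifying a Gibbs state by sending one particle far away is an idea found in Gallavotti and Verboven \cite{GV}.

Section \ref{sec:main} states the theorem and Section \ref{sec:proof} proves it. The classification of conserved quantities is Theorem \ref{thm:rigid}. Section \ref{sec:appl} contains an application to sound waves and an explicit range of densities. The process \eqref{eq:system} is constructed in the appendix.

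\medskip\noindent\textbf{Assumptions}:

\noindent$(\mathbf{A1})$ The activity $\lambda>0$ is fixed, and $L$ tends to infinity along the integers.

\noindent$(\mathbf{A2})$ The friction is $\nu=\gamma_L/L$, where $\gamma_L>0$ and $\gamma_L\to\gamma\in[0,\infty)$.

\begin{remark}
We do not prove \eqref{eq:euler} for $\nu=0$, and the speed at which $\gamma_L$ may vanish is not explicit. We also do not treat perturbations of macroscopic amplitude.
\end{remark}

\noindent\textbf{Notation:} We write $z=(q,v)$, $B_R$ for the ball of radius $R$ centred at $0$, and $\square=[-\frac12,\frac12)^3$. The spheres centred in $B_R$ generate the $\sigma$-field $\Ff_R$. A function is \emph{local} if it is $\Ff_R$-measurable for some $R$. We set $\tau_x\Psi(\omega)=\Psi(\omega-x)$ and $N_\psi=\sum_{q_i\in\square}\psi(v_i)$. The \emph{gap} between two spheres is $|q_i-q_j|-1$. A motion is \emph{regular} if each sphere has locally finitely many contacts, each with one other sphere and with nonzero normal relative velocity. The semigroup of \eqref{eq:system} is $P_t$. It preserves $\mu_L$, and its adjoint is $P_t^*=\Theta P_t\Theta$, where $\Theta$ reverses the velocities (see the appendix). Expectations are taken at equilibrium. Profiles carry the scalar product $(\cdot,\cdot)$ associated with
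\[
\|\phi\|^2=\int_{\T_1}\big(\chi r^2+\rho|u|^2+\tfrac32\rho\theta^2\big)\,dx,
\]
for which $S_t^*=\Theta S_t\Theta$. The constants $C,c>0$ never depend on $L$ or $R$.

\section{Main result}\label{sec:main}

For a bounded function $a\ge0$ with compact support in $\R^3$, let $\pi_a$ be the law of a Poisson process of centres with intensity $a(q)\,dq$, conditioned on the absence of overlaps. Let $\Yy_t(\phi)$ be the field \eqref{eq:localeq} evaluated at $\omega_{tL}$.

\begin{theorem}\label{thm:main}
Assume $(\mathbf{A1})$, $(\mathbf{A2})$ and the condition
\[
(\mathbf C)\ \left\|\
\begin{aligned}
&\text{There are }\lambda'>\lambda\text{ and }C,c>0\text{ such that, for all }a,a'\le\lambda'\text{ and all bounded }\Lambda\subset\R^3,\\
&\qquad\qquad\big\|\pi_a|_\Lambda-\pi_{a'}|_\Lambda\big\|_{TV}\le C|\Lambda|\exp\big(-c\operatorname{dist}(\Lambda,\{a\ne a'\})\big).
\end{aligned}
\right.
\]
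There is a sequence $\underline\gamma_L\to0$, depending only on $\lambda$, with the following property. Suppose that $\gamma_L\ge\underline\gamma_L$ for large $L$, which is automatic if $\gamma>0$. Then, for all $t\ge0$ and all profiles $\phi,\phi'$:

\noindent(i) if $\omega_0$ has law $\mu^\phi_L$,
\[
\lim_{L\to\infty}\big\|\operatorname{Law}(\omega_{tL})-\mu_L^{S_t\phi}\big\|_{TV}=0;
\]
(ii) if $\omega_0$ has law $\mu_L$,
\[
\lim_{L\to\infty}\E\big[\Yy_t(\phi')\Yy_0(\phi)\big]=(\phi',S_t\phi).
\]
\end{theorem}

Condition \condC{} is the usual strong spatial mixing property. It involves only the equilibrium state, and it is known to hold for $\lambda<3e/(4\pi)$ (Proposition \ref{prop:sufficient}). Statement (i) concerns the joint law of all the spheres. Local equilibria with distinct profiles stay at a positive distance in total variation, so (i) determines the limit equations.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

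\subsection{Preliminaries on equilibrium estimates, locality and the control of the Girsanov density}

A boundary condition amounts to setting the activity to zero near the outer spheres. Hence \condC{} gives a unique Gibbs state $\mu$ on $\R^3$, which is translation invariant. It also gives couplings of $\mu_L$ with $\mu$ that agree in $B_{L/4}$ with probability at least $1-Ce^{-cL}$. We fix such couplings. Both measures satisfy the Georgii--Nguyen--Zessin identity
\begin{equation}\label{eq:gnz}
\E\sum_{z\in\omega}h(z,\omega\setminus z)=\E\int h(z,\omega)\,\mathsf e(q,\omega)\,m(dz),
\end{equation}
where $\mathsf e(q,\omega)$ is the indicator that all centres of $\omega$ are at distance more than $1$ from $q$. In particular their correlation measures are bounded by $m^{\otimes n}$. If $G$ is $\Ff_R$-measurable and $G'$ depends only on the spheres outside $B_{R+d}$, then \condC{} and Ibragimov's covariance inequality for uniformly mixing $\sigma$-fields give
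\begin{equation}\label{eq:mix}
|\Cov(G,G')|\le CR^{3/2}e^{-cd}\|G\|_2\|G'\|_2 .
\end{equation}

We call $\Psi$ \emph{quasi-local} if
\[
\|\Psi\|_*:=\|\Psi\|_2+\sup_{R\ge1}R^4\big\|\Psi-\E[\Psi|\Ff_R]\big\|_2<\infty .
\]
On the torus the supremum is restricted to $R\le L/4$. Taking $R=|x|/8$ in this definition and using \eqref{eq:mix}, we get
\begin{equation}\label{eq:cov}
|\Cov(\tau_x\Psi,\Psi')|\le C(1+|x|)^{-4}\|\Psi\|_*\|\Psi'\|_* .
\end{equation}
Following \cite{Spohn}, let $\Hh$ be the Hilbert space generated by the quasi-local functions with the product
\[
\ip{\Psi}{\Psi'}=\int_{\R^3}\Cov_\mu(\tau_x\Psi,\Psi')\,dx .
\]
In $\Hh$, constants vanish and $\tau_x\Psi=\Psi$. By \eqref{eq:mix},
\begin{equation}\label{eq:localnorm}
\|G\|_\Hh\le CR^{3/2}\|G\|_2\qquad\text{if $G$ is $\Ff_R$-measurable and }R\ge1 .
\end{equation}
By \eqref{eq:cov} and dominated convergence, a sequence that is bounded for $\|\cdot\|_*$ and converges in $L^2(\mu)$ converges in $\Hh$. In particular, bounded local functions are dense.

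For functions $\Psi_L$ on the torus, we write $\Psi_L\rightsquigarrow\Psi$ if $\sup_L\|\Psi_L\|_*<\infty$ and $\Psi_L\to\Psi$ in $L^2$ under the couplings. For a fixed $k\in2\pi\mathbb Z^3\setminus\{0\}$, set
\[
\zeta(\Psi)=L^{-3/2}\int_{\T_L}e^{-ik\cdot x/L}\,\tau_x\Psi\,dx .
\]
If $\Psi_L\rightsquigarrow\Psi$ and $\Psi'_L\rightsquigarrow\Psi'$, dominated convergence gives
\begin{equation}\label{eq:fieldlimit}
\E\big[\zeta(\Psi_L)\overline{\zeta(\Psi'_L)}\big]=\int_{\T_L}e^{-ik\cdot x/L}\Cov(\tau_x\Psi_L,\Psi'_L)\,dx\longrightarrow\ip{\Psi}{\Psi'} .
\end{equation}

The \emph{$s$-cluster} $C_s(i)$ is the connected component of the sphere $i$ when spheres with gap at most $s$ are joined. Fix $\delta\in(0,1)$ such that $b:=\lambda|\{1\le|x|\le1+2\delta\}|\le1/(2e)$. Counting spanning trees,
\begin{equation}\label{eq:cluster}
\PP\big(|C_{2\delta}(i)|\ge n\text{ for some }q_i\in\square\big)\le\lambda\frac{n^{n-2}}{(n-1)!}\,b^{n-1}\le C2^{-n}.
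\end{equation}
For a Lipschitz function $\varphi$ of one position, define the \emph{cluster average}
\[
[\varphi]_i=\frac1\delta\int_0^\delta\frac1{|C_s(i)|}\sum_{j\in C_s(i)}\varphi(q_j)\,ds .
\]
Let $n=|C_\delta(i)|$. If the centres move by at most a small $h$, then $C_s(i)$ changes only for $s$ in a set of length $Cn^2h$. On this set the mean of $\varphi$ changes by at most $Cn\operatorname{Lip}\varphi$. Thus $[\varphi]_i$ is locally Lipschitz in the positions, and
\begin{equation}\label{eq:average}
[\varphi]_i=[\varphi]_j\ \text{ if $i$ and $j$ touch},\qquad\sum_j|\nabla_{q_j}[\varphi]_i|\le C|C_\delta(i)|^3\operatorname{Lip}\varphi\quad\text{a.e.}
\end{equation}

The next two lemmas show that the dynamics is local.

\begin{lemma}\label{lem:speed}
Let $0\le\nu\le C/L$ and $1\le R\le L/4$. Let $\Gg_R$ be the event that, at all times $|t|\le R$, every sphere centred in $B_R$ has speed at most $R^{1/10}$ and a $\delta$-cluster of at most $R^{1/10}$ spheres. For the stationary process, $\PP(\Gg_R^c)\le CR^{-8}$.
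\end{lemma}

\begin{proof}
We may assume that $R$ is large. Consider a collision whose larger outgoing speed lies in $(u,2u]$. For small $h$, at the next multiple of $h$ the pair has a gap at most $5uh$ and one speed above $u$. By \eqref{eq:gnz} and Fatou's lemma, the mean number of such collisions per unit time and volume is at most $Cue^{-u^2/4}$.

With probability at least $1-Ce^{-cL}$, all the processes $\sqrt{2\nu}W^i$ oscillate by at most $1$ on the unit subintervals of $[-L,L]$. On this event, suppose that a sphere in $B_{2R}$ has speed $s\ge R^{1/10}$ at some time. Go back to its last collision or to the last integer time, whichever is later. It then had a speed in $[s/2,2s]$ and was in $B_{2R+2s}$. Summing over dyadic speeds the collision bound and the Gaussian bound at integer times, we find that this happens for some $|t|\le R+1$ with probability at most $C\exp(-cR^{1/5})$.

Otherwise, a $\delta$-connected set of $\lfloor R^{1/10}\rfloor+1$ spheres which meets $B_R$ is $2\delta$-connected at the nearest multiple of $\delta R^{-1/10}/4$. We conclude by \eqref{eq:cluster} and a union bound.
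\end{proof}

Call a regular motion in $\R^3$ \emph{tempered} if, on each bounded time interval, the speeds and the sizes of the $\delta$-clusters in $B_R$ are $O(R^{1/10})$ as $R\to\infty$.

\begin{lemma}\label{lem:flow}
(a) On any time interval, a tempered motion with $\nu=0$ is determined by its state at one time. It exists for $\mu$-a.e.\ initial state, and defines a flow $\Phi_t$ which preserves $\mu$, commutes with translations and satisfies the bound of Lemma \ref{lem:speed}.

\noindent(b) If $H$ is a bounded function of this motion in a fixed bounded region of space-time, then $\|H\|_*\le C\|H\|_\infty$.

\noindent(c) Under $(\mathbf{A2})$, $P_tG\rightsquigarrow G\circ\Phi_t$ for all $t\ge0$ and all bounded local $G$.
\end{lemma}

\begin{proof}
Take two motions which satisfy $\Gg_R$, start with the same spheres in $B_R$, and give these spheres the same noises. Divide time into steps of length $\delta R^{-1/10}/4$. During one step, distinct $\delta$-clusters inside $B_R$ cannot touch. If the motions coincide in $B_r$ at the start of a step, the clusters which meet $B_{r-4R^{1/10}}$ are the same for both and evolve identically. So the motions coincide in $B_{r-5R^{1/10}}$ during the step. By induction, for large $R$,
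\begin{equation}\label{eq:locality}
\text{the two motions coincide in }B_{R/2}\text{ up to time }\sqrt R .
\end{equation}
For $\nu=0$ this also holds backward in time. Constant factors in the bounds are harmless, and uniqueness in (a) follows.

For existence, run the dynamics with $\nu=0$ on the tori of side $L=2^n$, from configurations coupled to one sample of $\mu$. By \eqref{eq:locality} with $R=L/4$ and the Borel--Cantelli lemma, the motion in any bounded region of space-time is eventually independent of $n$. The limit is regular, has law $\mu$ at each time, and inherits Lemma \ref{lem:speed}, so it is tempered. The group property and the translation covariance follow from uniqueness.

Next apply \eqref{eq:locality} to two equilibrium configurations which agree in $B_R$ and are conditionally independent given $\Ff_R$. This gives $\|H-\E[H|\Ff_R]\|_2^2\le C\|H\|_\infty^2R^{-8}$, hence (b). The same argument gives $\sup_L\|P_tG\|_*<\infty$.

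Finally, fix a large $R$ and compare the noisy motion on $\T_L$ with $\Phi$, on the event that both satisfy $\Gg_R$. The forcing of the finitely many spheres which start in $B_R$ tends to zero uniformly. Almost surely, $\Phi$ has no contact at the ends of the steps or at time $t$. By the stability of regular motions (see the appendix), the induction above applies with ``coincide'' replaced by ``differ by $o(1)$ at the ends of the steps''. Letting $L\to\infty$ and then $R\to\infty$, we get $G(\omega_t)\to G\circ\Phi_t$ in probability for bounded continuous local $G$. Both configurations have local laws which converge to $\mu$ in total variation, so continuity of $G$ can be dropped. This proves (c).
\end{proof}

The noise is useful to us only through the following estimate on the cost of a Girsanov transformation.

\begin{proposition}\label{prop:cost}
For $\Psi\in L^2(\mu_L)$, with derivatives in the weak sense,
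\[
2\nu\int_0^\infty\E\sum_i|\nabla_{v_i}P_t\Psi|^2\,dt\le\E|\Psi|^2 .
\]
The same holds for $P_t^*$.
\end{proposition}

\begin{proof}
Fix $T$, and set $h_t=P_{T-t}\Psi$ and $Z_t=h_t(\omega_t)$. When $\Psi$ is a positive probability density, $Z$ is the Girsanov density of the dynamics with the additional forces $2\nu\nabla_{v_i}\log h_t$. Its expansion into one stochastic integral per particle is
\begin{equation}\label{eq:expansion}
Z_T=Z_0+\sqrt{2\nu}\sum_i\int_0^T\nabla_{v_i}h_t(\omega_t)\cdot dW^i_t .
\end{equation}
This formula is linear in $\Psi$, and It\^o's isometry turns it into the claimed inequality on $[0,T]$.

To avoid any question of regularity at contacts, we apply \eqref{eq:expansion} to the split dynamics of the appendix, with step $\eta$, and to the corresponding functions $h^\eta_t$. The Hamiltonian steps do not change $Z$. During the other steps $h_t^\eta$ is given by Mehler's formula and is smooth in the velocities. So \eqref{eq:expansion} and the inequality hold for $h^\eta$. Since $h_t^\eta\to h_t$ boundedly in $L^2(\mu_L)$, the inequality passes to the limit by weak lower semicontinuity. Let $T\to\infty$, and conjugate by $\Theta$ for $P_t^*$.
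\end{proof}

\subsection{Conserved quantities with a finite cost}

This subsection concerns only the deterministic flow $\Phi$. A \emph{test field} is a bounded function $A(z,\omega)\in\R^3$ which is local in $\omega$, compactly supported in $z$, and $C^1$ in $v$ with bounded derivative. We set
\[
\Dd A(\omega)=\sum_{z\in\omega}(v\cdot A-\dv_vA)(z,\omega\setminus z).
\]
The operator $\Dd$ is the adjoint of the velocity gradient.

\begin{theorem}\label{thm:rigid}
Assume \condC. Let $\ell$ be a continuous linear form on $\Hh$ such that:

\noindent(a) $\ell(G\circ\Phi_t)=\ell(G)$ for all $t\ge0$ and all bounded local $G$;

\noindent(b) for some $K<\infty$, all balls $D$ and all test fields $A$ supported in $\{q\in D\}$,
\[
|\ell(\Dd A)|^2\le K|D|\ \E\sum_{z\in\omega}|A(z,\omega\setminus z)|^2 .
\]
Then $\ell=\ip{\cdot}{N_\psi}$, where $\psi$ is a linear combination of $1$, the components of $v$, and $|v|^2$.
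\end{theorem}

\begin{proof}
Taking real and imaginary parts, we may work with real functions. Composition with $\Phi_t$ preserves $\ip{\cdot}{\cdot}$, so (a) extends to every $\Psi$ such that $\Psi$ and $\Psi\circ\Phi_t$ are quasi-local. By (b) and the Riesz theorem, there is a unique $y(z,\omega)\in\R^3$ with
\begin{equation}\label{eq:y}
\ell(\Dd A)=\E\sum_{z\in\omega}y(z,\omega)\cdot A(z,\omega\setminus z),\qquad\E\sum_{q\in D}|y(z,\omega)|^2\le K|D| .
\end{equation}
It is translation covariant by uniqueness. For rational $t$, put $y_i(t)=y(z_i(t),\Phi_t\omega)$.

\medskip\noindent\emph{Step 1. Jacobi fields.} Call \emph{orbit} a regular noiseless motion of $n\in\{1,2\}$ spheres alone in $\R^3$. A \emph{Jacobi field} $\xi(t)\in\R^{3n}$ is the variation of the positions along a smooth family of orbits. It is affine between collisions.

For $n=2$, an orbit is a billiard trajectory in $\R^6$ outside the convex cylinder $\{|q_1-q_2|\le1\}$. At a collision, let $\mathbf n$ be the outer unit normal, $\mathsf R$ the reflection, and $\mathbf v^\pm$ the velocities after and before the collision. The variation of the contact point is the tangent vector $\hat\xi=\xi^\pm+s\,\mathbf v^\pm$, where $s$ is the variation of the collision time. Let $\mathsf S\ge0$ be the shape operator, so that the normal varies by $\mathsf S\hat\xi$. Differentiating the reflection law gives
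\[
\xi^+=\mathsf R\xi^-,\qquad\dot\xi^+=\mathsf R\dot\xi^--2(\mathbf v^-\cdot\mathsf S\hat\xi)\,\mathbf n-2(\mathbf v^-\cdot\mathbf n)\,\mathsf S\hat\xi .
\]
Hence, for two Jacobi fields $\xi$ and $\kappa$,
\begin{equation}\label{eq:jump}
\kappa^+\cdot\dot\xi^+-\kappa^-\cdot\dot\xi^-=2|\mathbf v^-\cdot\mathbf n|\ \hat\kappa\cdot\mathsf S\hat\xi .
\end{equation}
It follows that $\kappa\cdot\dot\xi-\dot\kappa\cdot\xi$ is constant, that $\xi\cdot\dot\xi$ has nonnegative jumps, and that $|\xi|^2$ is convex. A Jacobi field which vanishes at two times is therefore zero. Counting dimensions, exactly one Jacobi field takes prescribed values at two distinct times without contact.

\medskip\noindent\emph{Step 2. The field $y$ is a Jacobi field.} Fix rationals $t_1<t_2<t_3$, and an orbit without contact at these times. Let $\Uu$ be a small compact neighbourhood of it among orbits on $[t_1,t_3]$. The states at times $t_1,t_2,t_3$ are three smooth charts on $\Uu$. By Liouville's theorem and the conservation of energy, they induce the same measure $m^{\otimes n}$. We write $\dv$ for the divergence with respect to this measure. A tangent vector is a Jacobi field, with coordinates $(\xi(t_j),\dot\xi(t_j))$ in the $j$-th chart.

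Let $H$ be the following function of a motion of infinitely many spheres. It is a bounded local function of the configuration at time $t_2$, multiplied by the indicator that, at each time of $[t_1,t_3]$, all centres are at distance more than $1$ from those of every orbit in $\Uu$. For $g$ bounded and supported in $\Uu$, set
\[
O_j(g)(\omega)=\sum_Sg\big(\text{orbit with state $S$ at time }t_j\big)\,H\big((\Phi_{t-t_j}(\omega\setminus S))_t\big),
\]
where $S$ runs over the $n$-tuples of distinct spheres of $\omega$. The number of nonzero terms is bounded. By \eqref{eq:gnz} and Lemma \ref{lem:flow}(b), $O_j(g)$ is well defined and quasi-local. In a nonzero term, the orbit of $S$ and the motion of $\omega\setminus S$ do not touch, so by uniqueness their union is the motion of $\omega$ on $[t_1,t_3]$. Thus $O_j(g)\circ\Phi_{t_j}$ does not depend on $j$, and (a) gives
\begin{equation}\label{eq:three}
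\ell(O_1(g))=\ell(O_2(g))=\ell(O_3(g))=:\mathcal I(g).
\end{equation}

Let $\xi$ be a smooth vector field, compactly supported in the interior of $\Uu$, with $\xi(t_j)=0$. In the $j$-th chart it moves only velocities. If we replace $H$ by its conditional expectation given $\Ff_R$, then $O_j(-\dv\xi)$ becomes $\Dd A$ for a test field $A$. Applying \eqref{eq:y} and letting $R\to\infty$, we obtain
\begin{equation}\label{eq:vertical}
\mathcal I(-\dv\xi)=\E\sum_Sy_S(t_j)\cdot\dot\xi(t_j)\,H,\qquad y_S=(y_i)_{i\in S}.
\end{equation}

Fix $\mathbf e\in\R^{3n}$. For $j=1,3$, let $\xi_j$ be the Jacobi field with $\xi_j(t_j)=0$ and $\xi_j(t_2)=\mathbf e$. It depends smoothly on the orbit. Given a smooth cutoff $\alpha$ on $\Uu$, apply \eqref{eq:vertical} to $\alpha\xi_1$ at $t_1$, to $\alpha\xi_3$ at $t_3$, and to $\alpha(\xi_1-\xi_3)$ at $t_2$. The form $\mathcal I$ is linear, and both $\alpha$ and the local factor of $H$ are arbitrary. Therefore
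\begin{equation}\label{eq:threepoint}
y_S(t_1)\cdot\dot\xi_1(t_1)-y_S(t_3)\cdot\dot\xi_3(t_3)=y_S(t_2)\cdot(\dot\xi_1-\dot\xi_3)(t_2)
\end{equation}
almost surely, whenever the orbit of $S$ lies in the interior of $\Uu$ and the indicator equals one. Using a countable base of neighbourhoods, \eqref{eq:threepoint} holds almost surely for all $S$ which touch no other sphere during $[t_1,t_3]$.

By Step 1, every Jacobi field $\kappa$ satisfies \eqref{eq:threepoint} in place of $y_S$. Take the one which equals $y_S$ at $t_1$ and $t_2$. The map $\mathbf e\mapsto\dot\xi_3(t_3)$ is injective, hence onto, so $y_S(t_3)=\kappa(t_3)$. With $n=1$, this shows that $y_i$ extends to an affine function on each free flight of the sphere $i$. With $n=2$, it shows that $(y_i,y_j)$ is a Jacobi field across each collision of $i$ and $j$. By Fatou's lemma, the bound in \eqref{eq:y} holds for the extension at every time.

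\medskip\noindent\emph{Step 3. The field $y$ is constant on free flights.} Let $w(t,x)$ be a Lipschitz function, equal to $1$ for $|t|\le\frac12$, $|x|\le1$, and supported in $|t|\le1$, $|x|\le2$. Set $w_i(t)=[w(t/R,\cdot/R)]_i$. On $\Gg_{4R}$ and for large $R$, we have $w_i=0$ if $q_i\notin B_{3R}$, and $w_i=1$ if $|t|\le R/2$ and $q_i\in B_{R/2}$. Moreover $|\dot w_i|\le CR^{-3/5}$ by \eqref{eq:average}.

The function $\sum_iw_i^2\,y_i\cdot\dot y_i$ involves finitely many spheres and collisions, and vanishes at $t=\pm R$. Colliding spheres have equal weights, so its jumps are nonnegative by \eqref{eq:jump}. Consequently
\[
\int\sum_i\big(w_i^2|\dot y_i|^2+2w_i\dot w_i\,y_i\cdot\dot y_i\big)\,dt\le0,\qquad\text{and so}\qquad\int\sum_iw_i^2|\dot y_i|^2\,dt\le4\int\sum_i\dot w_i^2|y_i|^2\,dt .
\]
A ball of radius $R$ contains at most $CR^3$ spheres. With \eqref{eq:y} we obtain
\[
\E\int_{-R/2}^{R/2}\sum_{q_i\in B_{R/2}}\min(1,|\dot y_i|^2)\,dt\le CR^4\big(R^{-6/5}+\PP(\Gg_{4R}^c)\big)=o(R^4).
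\]
By stationarity under integer translations of space-time, $\dot y_i=0$ almost surely.

\medskip\noindent\emph{Step 4. The form $\ell$ does not see rearrangements of the centres.} Take $n=1$ and $(t_1,t_2,t_3)=(-\tau,0,\tau)$. Let $\alpha\in C_c^\infty(\R^6)$, with small support, be a function of the state at time $0$. The constant Jacobi field $\alpha\mathbf e$ is the sum of $\alpha\mathbf e\,t/\tau$ and $\alpha\mathbf e\,(1-t/\tau)$. By \eqref{eq:vertical} and Step 3,
\[
\mathcal I(-\mathbf e\cdot\nabla_q\alpha)=\tau^{-1}\,\E\sum_i\alpha\,\mathbf e\cdot(y_i(0)-y_i(\tau))\,H=0 .
\]
Choose the local factor $H_0$ of $H$ so that it vanishes unless all centres are at distance more than $1$ from the spatial support of $\alpha$. As $\tau\to0$, $H$ tends to $H_0$ in $L^2$ and stays bounded for $\|\cdot\|_*$. Hence
\begin{equation}\label{eq:nograd}
\ell\Big(\sum_{z\in\omega}\nabla_q\alpha(z)\,H_0(\omega\setminus z)\Big)=0 .
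\end{equation}

By \eqref{eq:localnorm}, there is a centred $\Ff_R$-measurable function $f_R$, with $\|f_R\|_2\le CR^{3/2}$, such that $\ell(G)=\E[f_RG]$ for $\Ff_R$-measurable $G$. Fix the spheres in $B_R\setminus B_{R-1}$, and the number and velocities of those in $B_{R-1}$. The centres of the latter are then uniformly distributed on the open set where all gaps are positive. By \eqref{eq:gnz} and \eqref{eq:nograd}, all the partial derivatives of $f_R$ vanish on this set in the sense of distributions. So $f_R$ is a.e.\ constant on each of its connected components.

Fix $r\ge1$. Call the spheres in $B_r$ \emph{inner}, and those in $B_R\setminus B_r$ \emph{outer}. Let $\mathcal A_R$ be the event that the $\delta$-clusters formed by the outer spheres alone have diameter at most $\sqrt R$. We claim that on $\mathcal A_R$, for large $R$, all placements of the labelled inner spheres in $B_r$ with positive gaps lie in one component.

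To see this, let $\Pi$ be the nearest-point projection onto $\overline B_{r+1}$. Set $\mathbf b(x)=A_0\,\Pi(x)\,\sigma(|x|/R)$, where $A_0=A_0(r)$ is large and $\sigma$ is Lipschitz, equal to $1$ on $[0,\frac12]$ and to $0$ beyond $\frac34$. For $s\in[0,1]$, move the inner spheres, and the clusters which meet $B_{R/3}$, by $q\mapsto q+s\mathbf b(q)$. Their mutual distances do not decrease, because $\Pi$ is monotone. Translate every other cluster rigidly by $s\mathbf b(x)$, where $x$ is one of its centres. All displacements are bounded independently of $R$, and $\mathbf b$ has Lipschitz constant $O(1/R)$ outside $B_{R/4}$. So a translated sphere moves by $O(R^{-1/2})<\delta$ relative to any sphere which could reach it. No contact occurs, and the spheres outside $B_{4R/5}$ do not move.

At $s=1$, the outer spheres lie outside $B_{(1+A_0)r}$, at positions which do not depend on the inner placement. Their distance to each inner sphere is at least $1+A_0$. The inner spheres have been dilated by the factor $1+A_0$. We can contract them, without contact, until this factor is $4$. Their mutual distances still exceed $4$, so they can be moved one at a time, going around each other, to the points $(4r+4j,0,0)$, where $j$ is the label. There are at most $Cr^3$ of them, so there is enough room if $A_0$ is large. The final configuration does not depend on the inner placement, which proves the claim.

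Let $\mathcal K_r$ be the $\sigma$-field generated by the spheres outside $B_r$ and by the set of velocities of those inside. By the claim and Fubini's theorem, $f_R\mathbf 1_{\mathcal A_R}$ is $\mathcal K_r$-measurable. If $G$ is bounded and local and $\E[G|\mathcal K_r]=0$, then $|\ell(G)|\le CR^{3/2}\PP(\mathcal A_R^c)^{1/2}$. This tends to zero by \eqref{eq:cluster}. We have shown that
\begin{equation}\label{eq:canonical}
\E[G|\mathcal K_r]=0\quad\Longrightarrow\quad\ell(G)=0 .
\end{equation}

\noindent\emph{Step 5. The form $\ell$ is a one-body quantity.} Let $\alpha(q)$, $\beta(v)$ and $G$ be bounded, with $\alpha$ compactly supported and $G$ local. Put $\bar\beta=\lambda\int\beta M$ and
\[
U=\sum_{z\in\omega}\alpha(q)\beta(v)G(\omega\setminus z),\quad U'=G\int\alpha(q)\,\mathsf e(q,\omega)\,dq,\quad V=N_\beta,\quad V'=\int_\square\mathsf e(q,\omega)\,dq .
\]
By \eqref{eq:gnz}, $\E U=\bar\beta\,\E U'$, $\E V=\bar\beta\,\E V'$ and $\E V'=\rho/\lambda$.

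Take $|x|$ large, then $r$ large, and let $f$ be bounded and $\mathcal K_r$-measurable. The value $f(\omega\cup(q,v))$ does not depend on $q\in B_r$. So, by \eqref{eq:gnz}, both $\E[fU\tau_xV']$ and $\E[fU'\tau_xV]$ equal
\[
\E\int\!\!\int_{\square+x}f(\omega\cup z)\,\alpha(q)\beta(v)\,G(\omega)\,\mathsf e(q,\omega)\,\mathsf e(q',\omega)\,dq'\,m(dz).
\]
Thus \eqref{eq:canonical} gives $\ell(U\tau_xV')=\ell(U'\tau_xV)$.

We average this identity over $x=x_2-x_1$, with $x_1\in B_R$ and $x_2\in B_R+(4R,0,0)$. By translation invariance, the left side becomes
\[
\ell(U)\,\E V'+\E U\,\ell(V')+\ell(U_RV'_R),
\]
where $U_R$ and $V'_R$ are the means of $\tau_{x_1}U-\E U$ and $\tau_{x_2}V'-\E V'$. By \eqref{eq:mix}, $\|U_RV'_R\|_2\le CR^{-3}$. By \eqref{eq:localnorm}, the last term is $O(R^{-3/2})$. The right side is treated in the same way, and letting $R\to\infty$ yields
\[
\E V'\ \ell(U-\bar\beta U')=\E U'\ \ell(V-\bar\beta V').
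\]
The map $\beta\mapsto\ell(V-\bar\beta V')$ is bounded on $L^2(M)$, so it equals $\rho\int\beta\psi M$ for some $\psi\in L^2(M)$. Hence
\[
\ell(U-\bar\beta U')=\lambda\,\E U'\int\beta\psi M .
\]

By \eqref{eq:gnz}, the form $\ip{\cdot}{N_\psi}$ satisfies the same identity. The difference $\ell'=\ell-\ip{\cdot}{N_\psi}$ therefore vanishes on all the functions $U-\bar\beta U'$. By \eqref{eq:gnz} again, its densities satisfy $f'_R(\omega\cup z)=f'_R(\omega)$ for almost every admissible insertion in $B_{R-1}$. Removing the spheres one at a time, we see that $f'_R$ depends only on those in $B_R\setminus B_{R-1}$. For a fixed local $G$, \eqref{eq:mix} then gives $|\ell'(G)|\le C_GR^{3/2}e^{-cR}\to0$. So $\ell=\ip{\cdot}{N_\psi}$.

\medskip\noindent\emph{Step 6. The function $\psi$ is a collision invariant.} Fix incoming data $(v_1,v_2,n)$, with $(v_1-v_2)\cdot n<0$. We use \eqref{eq:three} near an orbit which undergoes this collision at the origin between $t_1$ and $t_3$, and we take for $H$ the indicator alone. If $t_3-t_1$ and $\Uu$ are small, then $\E H>0$. Indeed $B_{10}$ is empty with positive probability, and $B_5$ then remains empty for a positive time.

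For $\int g\,dm^{\otimes2}=0$, two applications of \eqref{eq:gnz} give
\[
\ip{O_j(g)}{N_\psi}=\E H\int g\,\big(\psi(v_1(t_j))+\psi(v_2(t_j))\big)\,dm^{\otimes2}.
\]
So $\psi(v_1')+\psi(v_2')-\psi(v_1)-\psi(v_2)$, where primes denote outgoing velocities, is a.e.\ locally constant on the set of incoming data. This set is connected, and the involution $(v_1,v_2,n)\mapsto(v_1',v_2',-n)$ changes the sign of the function. The constant is therefore zero. Finally, a measurable function $\psi$ with $\psi(v_1')+\psi(v_2')=\psi(v_1)+\psi(v_2)$ a.e.\ is a linear combination of $1$, $v$ and $|v|^2$ \cite[Section 3.1]{CIP}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\psi_0=1$, $(\psi_1,\psi_2,\psi_3)=v$, $\psi_4=(|v|^2-3)/2$, and $N_a=N_{\psi_a}$. These five vectors are orthogonal in $\Hh$, with squared norms $\chi,\rho,\rho,\rho,\frac32\rho$. We first prove the Boltzmann--Gibbs principle.

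\begin{proposition}\label{prop:BG}
Let $\Psi_L\rightsquigarrow\Psi$, with $\Psi$ orthogonal to $N_0,\dots,N_4$. Set $\zeta_s=\zeta(\Psi_L)(\omega_{sL})$ and
\[
\varepsilon_L=\operatorname{Re}\int_0^\infty e^{-s}\,\E\big[\overline{\zeta_0}\,\zeta_s\big]\,ds .
\]
For $\alpha\in C^1([0,t])$ we have $\E|\int_0^t\alpha(s)\zeta_s\,ds|^2\le C_\alpha\varepsilon_L$. If $\gamma>0$, then $\varepsilon_L\to0$.
\end{proposition}

\begin{proof}
If $\varrho$ is the spectral measure of the stationary process $(\zeta_s)$, then $\varepsilon_L=\int(1+x^2)^{-1}\varrho(dx)$. The squared Fourier transform of $\alpha\mathbf 1_{[0,t]}$ is at most $C_\alpha(1+x^2)^{-1}$. This proves the first assertion.

For the second, set
\[
F=\int_0^\infty e^{-s}P^*_{sL}\zeta(\Psi_L)\,ds,\qquad\ell_L(G)=\E\big[\overline F\,\zeta(G)\big],
\]
so that $\varepsilon_L=\operatorname{Re}\ell_L(\Psi_L)$. By \eqref{eq:fieldlimit}, the semigroup property and Proposition \ref{prop:cost},
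\begin{equation}\label{eq:F}
\|F\|_2\le C,\qquad\|P_t^*F-F\|_2\le Ct/L,\qquad\E\sum_i|\nabla_{v_i}F|^2\le C/\gamma_L .
\end{equation}
Take limits along any free ultrafilter. By \eqref{eq:fieldlimit}, the formula $\ell(G)=\lim\ell_L(G)$, for bounded local $G$, defines a continuous linear form on $\Hh$. Moreover $\ell_L(\Psi'_L)\to\ell(\Psi')$ whenever $\Psi'_L\rightsquigarrow\Psi'$.

Since $P_t$ commutes with translations, the second bound in \eqref{eq:F} gives $\ell_L(P_tG)-\ell_L(G)\to0$. By Lemma \ref{lem:flow}(c), $\ell$ satisfies hypothesis (a) of Theorem \ref{thm:rigid}.

Next, $\tau_xF=e^{ik\cdot x/L}F$. Hence $\ell_L(G)=L^{3/2}\E[\overline FG]$, and the spheres in a ball $D$ carry exactly the fraction $|D|/L^3$ of the last sum in \eqref{eq:F}. For a test field supported in $D$, we get
\[
|\ell_L(\Dd A)|^2=L^3\Big|\E\sum_i\nabla_{v_i}\overline F\cdot A(z_i,\omega\setminus z_i)\Big|^2\le\frac{C|D|}{\gamma_L}\,\E\sum_i|A(z_i,\omega\setminus z_i)|^2 .
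\]
So (b) holds with $K=C/\gamma$. Theorem \ref{thm:rigid} gives $\ell(\Psi)=0$. As the ultrafilter is arbitrary, $\varepsilon_L\to0$.
\end{proof}

We now turn to the theorem, and first write the conservation laws without collision terms. Let $\varphi(q)=e^{-ik\cdot q/L}$, $X=\sum_jv_j\cdot\nabla_{q_j}$, and
\[
Y_a=L^{-3/2}\sum_i[\varphi]_i\,\psi_a(v_i).
\]
By \eqref{eq:average}, $Y_a$ does not jump at collisions. With $(d_0,\dots,d_4)=(0,1,1,1,2)$, It\^o's formula gives
\begin{equation}\label{eq:ito}
dY_a=XY_a\,dt-\nu d_aY_a\,dt+\sqrt{2\nu}\,L^{-3/2}\sum_i[\varphi]_i\,\nabla\psi_a(v_i)\cdot dW^i_t .
\end{equation}
In infinite volume, let $\mathsf V_i=X[\mathrm{id}]_i$ be the velocity of the averaged position, and define the currents
\[
J_a=\sum_{q_i\in\square}\mathsf V_i\,\psi_a(v_i)\in\R^3 .
\]
Here $\mathsf V_i=\sum_j\mathsf B_{ij}v_j$, where the matrices $\mathsf B_{ij}$ depend only on positions and $\sum_j\mathsf B_{ij}=I$.

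Put $n_i=|C_\delta(i)|$. Applying \eqref{eq:average} to $\varphi$ minus its linearization at $q_i$, we find, for $n_i\le L/8$,
\[
\Big|\frac{[\varphi]_i}{\varphi(q_i)}-1\Big|\le\frac{Cn_i}L,\qquad\Big|\frac{L\,X[\varphi]_i}{\varphi(q_i)}+ik\cdot\mathsf V_i\Big|\le\frac{Cn_i^4}L\max_{j\in C_\delta(i)}|v_j| .
\]
Both quotients are translation invariant functions of the cluster, with polynomial bounds for all $n_i$. For any such functions $g_i$, the sum $L^{-3/2}\sum_i\varphi(q_i)g_i$ equals $\zeta(\sum_{q_i\in\square}g_i)$, up to a constant factor tending to one. By \eqref{eq:cluster} and \eqref{eq:fieldlimit}, we may therefore replace $[\varphi]_i$ by $\varphi(q_i)$ in $Y_a$, and in the martingale up to time $tL$, with errors tending to zero in $L^2$. Moreover
\begin{equation}\label{eq:current}
L\,XY_a=\zeta(\Psi_{a,L}),\qquad\Psi_{a,L}\rightsquigarrow-ik\cdot J_a .
\end{equation}

Next we project the currents on the $N_b$. Stationarity of the dynamics with $\nu=0$ gives $\E[XY_a\overline{Y_b}+Y_a\overline{XY_b}]=0$. Since $k$ is arbitrary, $\ip{J_a}{N_b}=\ip{J_b}{N_a}$. By parity in the velocities, this vanishes unless exactly one of $a,b$ lies in $\{1,2,3\}$. For $j,l\in\{1,2,3\}$, Gaussian integration by parts gives
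\[
\ip{J_0^j}{N_l}=\rho\,\delta_{jl},\qquad\ip{J_4^j}{N_l}=\E J_l^j .
\]
In particular $N_0\ne0$ in $\Hh$, so $\chi>0$. On the torus, applying $\lambda\partial_\lambda$ to an expectation gives its covariance with the number of spheres. Our estimates hold with the same $\delta$ at all smaller activities, so this relation passes to the limit in integrated form:
\[
\lambda\partial_\lambda\E J^j_l=\ip{J_l^j}{N_0}=\rho\,\delta_{jl}.
\]
Since $\E J_l^j\to0$ as $\lambda\to0$, we obtain $\E J_l^j=p\,\delta_{jl}$. The projections of $J_0^j$, $J_l^j$ and $J_4^j$ are thus, in this order,
\begin{equation}\label{eq:proj}
N_j,\qquad\delta_{jl}\Big(\frac\rho\chi N_0+\frac{2p}{3\rho}N_4\Big),\qquad\frac p\rho N_j .
\end{equation}
These are the fluxes of \eqref{eq:euler} in the variables $(\chi r,\rho u,\frac32\rho\theta)$.

Apply Proposition \ref{prop:BG} to $\Psi_{a,L}$ minus the projection of its limit. This gives countably many quantities $\varepsilon_L$, indexed by $(k,a)$. Each tends to zero along every sequence $\gamma_L$ with a positive finite limit, hence uniformly for $\gamma_L\in[1/j,j]$, for every $j$. By a diagonal argument there is a sequence $j_L\to\infty$ such that each tends to zero uniformly for $\gamma_L\in[1/j_L,j_L]$. We set $\underline\gamma_L=1/j_L$. From now on $\gamma=0$ is allowed.

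Fix $t$ and $\phi$, and let $\phi_s=S^*_{t-s}\phi$, with components $(r_s,u_s,\theta_s)$. Combining \eqref{eq:ito}, \eqref{eq:current}, \eqref{eq:proj} and Proposition \ref{prop:BG}, we get
\begin{equation}\label{eq:decomp}
\Yy_t(\phi)-\Yy_0(S_t^*\phi)-\Mm\longrightarrow0\ \text{ in }L^2,\qquad\Mm=\sqrt{2\nu}\,L^{-3/2}\sum_i\int_0^{tL}\nabla_v\phi_{s/L}(q_i/L,v_i)\cdot dW^i_s .
\end{equation}
This is first obtained for trigonometric polynomials, the mode $k=0$ having no current. It extends to smooth profiles because the three terms are bounded in $L^2$, uniformly in $L$, by a fixed Sobolev norm of $(r,u,\theta)$. Since $\E[\Mm|\omega_0]=0$, statement (ii) follows.

It remains to prove (i). By the static law of large numbers and the energy identity for \eqref{eq:euler},
\begin{equation}\label{eq:bracket}
\langle\Mm\rangle\longrightarrow2\gamma\rho\int_0^t\!\!\int_{\T_1}\big(|u_s|^2+3\theta_s^2\big)\,dx\,ds=\|\phi\|^2-\|S_t^*\phi\|^2\qquad\text{in probability}.
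\end{equation}
We also have the sub-Gaussian asymptotics
\begin{equation}\label{eq:subgauss}
\log\E\,e^{s\Yy(\phi)}\longrightarrow\tfrac12s^2\|\phi\|^2\qquad(s\in\R).
\end{equation}
Indeed, the left side and its derivative vanish at $s=0$, and its second derivative is the variance of $\Yy(\phi)$ under $\mu_L^{s\phi}$. This state has an activity function $\lambda(1+O(L^{-3/2}))\le\lambda'$, and conditionally independent Gaussian velocities whose parameters tend uniformly to those of $M$. By \condC, its covariances decay exponentially and its local laws converge to $\mu$, uniformly in space and for bounded $s$. So the variance tends to $\|\phi\|^2$.

Now consider two weights on the space of paths:
\[
Z=\Gamma^\phi(\omega_{tL}),\qquad Z'=\Gamma^{S_t^*\phi}(\omega_0)\,\exp\big(\Mm-\tfrac12\langle\Mm\rangle\big).
\]
The second is the Girsanov density of the spheres started from $\mu_L^{S_t^*\phi}$ and driven by the additional one-body force $2\nu L^{-3/2}\nabla_v\phi_{s/L}$. By \eqref{eq:decomp}, \eqref{eq:bracket} and \eqref{eq:subgauss}, $Z'/Z\to1$ in probability. By \eqref{eq:subgauss}, $\sup_L\E Z^2<\infty$. Hence $\E(Z-Z')_+\to0$. Since $\E[Z'|\omega_0]\le\Gamma^{S_t^*\phi}(\omega_0)$, Jensen's inequality gives
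\[
\E\big(P_{tL}\Gamma^\phi-\Gamma^{S_t^*\phi}\big)_+\longrightarrow0 .
\]
Both functions are probability densities, so their difference tends to zero in $L^1(\mu_L)$. We apply this to $\Theta\phi$ and use $P_t^*=\Theta P_t\Theta$ and $S_t=\Theta S_t^*\Theta$. We obtain $\|P^*_{tL}\Gamma^\phi-\Gamma^{S_t\phi}\|_{L^1(\mu_L)}\to0$, which is (i).\qed

\section{An application and a sufficient condition for Theorem \ref{thm:main}}\label{sec:appl}

\subsection{Application to the propagation of sound}

Define the isothermal and adiabatic sound speeds by
\[
c_T^2=\frac\rho\chi,\qquad c_S^2=\frac\rho\chi+\frac{2p^2}{3\rho^2}.
\]

\begin{corollary}
In the setting of Theorem \ref{thm:main}, let $\gamma=0$ and start from equilibrium. Then
\[
\E\big|\Yy_t(\phi)-\Yy_0(S_t^*\phi)\big|^2\longrightarrow0,
\]
and the finite-dimensional laws of $(\Yy_t)$ converge to those of the centred Gaussian field with the covariance in (ii). For $k\in2\pi\mathbb Z^3\setminus\{0\}$, the density mode $\hat n_k(t)=L^{-3/2}\sum_ie^{-ik\cdot q_i(tL)/L}$ satisfies
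\[
\lim_{L\to\infty}\E\big[\hat n_k(t)\overline{\hat n_k(0)}\big]=\chi\Big(1-\frac{c_T^2}{c_S^2}+\frac{c_T^2}{c_S^2}\cos(c_S|k|t)\Big).
\]
\end{corollary}

The last formula is the Landau--Placzek prediction for the central peak and the two sound peaks of the dynamic structure factor.

\begin{proof}
Since $\E\Mm^2\le C\gamma_L$, the first assertion follows from \eqref{eq:decomp}. The second then follows from \eqref{eq:subgauss}. By \eqref{eq:euler}, the function $\varpi=r+p\theta/\rho$ satisfies $\partial_t\varpi=-c_S^2\dv u$ and $\partial_tu=-\nabla\varpi$, while $r-(c_T^2/c_S^2)\varpi$ is constant in time. We solve these equations with $u=\theta=0$ initially and apply (ii).
\end{proof}

\subsection{A sufficient condition for Theorem \ref{thm:main}}

\begin{proposition}\label{prop:sufficient}
Condition \condC{} holds for $\lambda<3e/(4\pi)$. This range covers all volume fractions $\pi\rho/6\le0.09$.
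\end{proposition}

\begin{proof}
Michelen and Perkins \cite{MP} prove the estimate in \condC{} for every repulsive pair potential $\mathcal V$ of finite range, and for all activity functions bounded by some $\lambda'<e/\Delta$. Here $\Delta$ is their potential-weighted connective constant, which satisfies $\Delta\le\int(1-e^{-\mathcal V})$. For spheres of diameter one, this integral is $4\pi/3$.

By \eqref{eq:gnz}, $\rho=\lambda\,\E\,\mathsf e(0,\omega)\ge\lambda(1-\frac{4\pi}3\rho)$. As $\lambda\uparrow3e/(4\pi)$, the resulting lower bound on $\pi\rho/6$ tends to $e/(8(1+e))>0.09$. Since $\rho$ is continuous on this range and vanishes as $\lambda\to0$, all smaller values are attained.
\end{proof}

\section{Appendix}

\textbf{Stability of regular motions}: Consider finitely many spheres with continuous forcing. Between contacts the equations are linear. Near a regular contact, the gap decreases strictly before the collision and increases strictly after it, at a rate bounded below, and the two spheres stay away from the others. These properties persist if the initial state changes slightly and the accumulated forcing changes slightly in the uniform norm. By induction on the collisions, a regular motion on $[0,t]$ without contact at $0$ or $t$ is unique. Perturbed motions are regular and have the same collisions, and their state at time $t$ converges as the perturbation vanishes.

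\medskip\noindent\textbf{Construction of \eqref{eq:system}}: For $\nu=0$, the flow on $\T_L$ is regular for almost every initial state, preserves $\mu_L$, and is reversed by $\Theta$ \cite[Section 4.2]{CIP}. For $\nu>0$, fix the number of spheres and start from equilibrium. Let $T^*$ be the lifetime of the regular solution.

The \emph{split dynamics} with step $\eta$ alternates two operations. The first applies the noiseless flow of duration $\eta$, instantaneously. The second runs the Ornstein--Uhlenbeck equations for the velocities during a time $\eta$, with frozen positions. Both preserve $\mu_L$. By stability, the split dynamics converges to the solution before $T^*$, uniformly in the positions and, away from collision times, in the velocities. Fatou's lemma shows first that a fixed time is almost surely not a collision time, and then that
\begin{equation}\label{eq:subinv}
\PP(\omega_t\in\cdot\,,\ t<T^*)\le\mu_L .
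\end{equation}

Collisions preserve the kinetic energy, so by It\^o's formula the speeds are almost surely bounded on $[0,T^*\wedge T)$. We work on the event that the total kinetic energy is bounded by a given constant, and that the Brownian increments over times at most $h$ are at most $h^{2/5}$. Call a configuration \emph{bad} if some sphere has two gaps smaller than $Ch$, or if some pair has a gap smaller than $Ch$ and a normal relative speed smaller than $h^{1/3}$. From any other configuration, the solution extends regularly beyond a time $h$. The bad configurations have measure $O(h^{4/3})$. By \eqref{eq:subinv}, the probability of meeting one at a multiple of $h$ before $T^*\wedge T$ is $O(h^{1/3})$. Hence $T^*=\infty$ almost surely, and $\mu_L$ is invariant.

The transition operators of the split dynamics converge to $P_t$ on bounded continuous functions. They are contractions, so they converge strongly on $L^2(\mu_L)$. Their adjoints are obtained by reversing the order of the steps and conjugating by $\Theta$. The order does not affect the limit, and therefore $P_t^*=\Theta P_t\Theta$.

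\begin{thebibliography}{99}
\small
\bibitem{Alexander} R. Alexander. Time evolution for infinitely many hard spheres. \emph{Comm. Math. Phys.} 49, 1976.
\bibitem{BBP} J. Bedrossian, A. Blumenthal and S. Punshon-Smith. A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. \emph{Invent. Math.} 227, 2022.
\bibitem{BHN} H. Berestycki, F. Hamel and N. Nadirashvili. Elliptic eigenvalue problems with large drift and applications to nonlinear propagation phenomena. \emph{Comm. Math. Phys.} 253, 2005.
\bibitem{BGS} T. Bodineau, I. Gallagher and L. Saint-Raymond. From hard sphere dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the Boltzmann--Grad limit. \emph{Ann. PDE} 3, 2017.
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella. Long-time correlations for a hard-sphere gas at equilibrium. \emph{Comm. Pure Appl. Math.} 76, 2023.
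\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti. \emph{The Mathematical Theory of Dilute Gases}. Springer, 1994.
\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v s. Diffusion and mixing in fluid flow. \emph{Ann. of Math.} 168, 2008.
\bibitem{DHM} Y. Deng, Z. Hani and X. Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800, 2025.
\bibitem{DJW} Y. Deng, N. Jiang and Y. Wu. Long time derivation of the Boltzmann equation from dynamics of short-range potentials. arXiv:2611.20208, 2026.
\bibitem{Doyon} B. Doyon. Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems. \emph{Comm. Math. Phys.} 391, 2022.
\bibitem{GV} G. Gallavotti and E. Verboven. On the classical KMS boundary condition. \emph{Nuovo Cimento B} 28, 1975.
\bibitem{GS} B. M. Gurevich and Yu. M. Suhov. Stationary solutions of the Bogoliubov hierarchy equations in classical statistical mechanics, 1. \emph{Comm. Math. Phys.} 49, 1976, and its sequels.
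\bibitem{Jabir} J.-F. Jabir. Rate of propagation of chaos for diffusive stochastic particle systems via Girsanov transformation. arXiv:1907.09096, 2019.
\bibitem{LO} C. Liverani and S. Olla. Ergodicity in infinite Hamiltonian systems with conservative noise. \emph{Probab. Theory Related Fields} 106, 1996.
\bibitem{LW} C. Liverani and M. Wojtkowski. Ergodicity in Hamiltonian systems. \emph{Dynamics Reported} 4, 1995.
\bibitem{MP} M. Michelen and W. Perkins. Strong spatial mixing for repulsive point processes. \emph{J. Stat. Phys.} 189, 2022.
\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155, 1993.
\bibitem{OX} S. Olla and L. Xu. Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit. \emph{Nonlinearity} 33, 2020.
\bibitem{OAI} OpenAI. Hard-sphere fluctuations on the regular Boltzmann lifespan. Preprint, github.com/openai/math, 2026.
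\bibitem{PS} M. Pulvirenti and S. Simonella. Some considerations on the fluid-dynamical limit of particle systems. arXiv:2609.18550, 2026.
\bibitem{Simanyi} N. Sim\'anyi. Singularities and non-hyperbolic manifolds do not coincide. \emph{Nonlinearity} 26, 2013.
\bibitem{Sinai} Ya. G. Sinai. Dynamical systems with elastic reflections. \emph{Russian Math. Surveys} 25, 1970.
\bibitem{Spohn} H. Spohn. \emph{Large Scale Dynamics of Interacting Particles}. Springer, 1991.
\end{thebibliography}

\end{document}
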